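\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\MM}{\mathcal M}
\newcommand{\BM}{\overline{\mathcal M}}
\newcommand{\BEff}{\overline{\operatorname{Eff}}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\ep}{\epsilon}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}

\title{The pseudo-effective cone of $\BM_{g,n}$ is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

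\begin{abstract}
For every genus $g$ and every sufficiently large $n$, we prove that no algorithm decides whether a divisor class on the moduli space of stable $n$-pointed genus $g$ curves is pseudo-effective.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The cone $\BEff(\BM_{g,n})$ of pseudo-effective divisors governs the birational geometry of the moduli space of stable pointed curves. Describing it has been a basic goal since Harris and Mumford \cite{HM} placed the canonical class of $\BM_g$ in its interior for large odd $g$. Chen and Coskun \cite{CC} found the first cases in which finitely many divisors do not suffice: on $\BM_{1,n}$ with $n\geq 3$, the primitive relations $\sum a_ip_i=0$ in the Jacobian give infinitely many extremal rays. The cone is now also known to be non-polyhedral for $g\geq 2$ and $n\geq 2$ by work of Mullane \cite{Mu1,Mu2}. In genus zero, this was proved for $n\geq 10$ by Castravet, Laface, Tevelev and Ugaglia \cite{CLTU}, for $n\geq 8$ by Mullane \cite{Mu3}, and for $n=7$ by Braun \cite{Br}.

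These results leave the original goal intact. A cone with infinitely many extremal rays can still have an explicit description, as the cone of positive semidefinite matrices does. One may therefore hope to describe $\BEff(\BM_{g,n})$ by infinite families of divisors, round pieces and group actions. The least one would ask of such a description is that it tell whether a given class lies in the cone.

We show that this is impossible in every genus. We work over $\bbC$, and we specify a divisor class by its coefficients in a basis of the rational Picard group.

\begin{theorem}
\label{thm:main}
There is an absolute constant $N_0$ with the following property. Fix $g\geq 0$ and $n\geq N_0(g+1)+3$. Then there is a computable sequence $D_0,D_1,\ldots$ of integral divisor classes on $\BM_{g,n}$ such that $D_e$ is pseudo-effective if and only if the $e$th Turing machine never halts. In particular, no algorithm decides membership in $\BEff(\BM_{g,n})$.
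\end{theorem}

Note that the moduli space is fixed and only the class varies. The theorem also shows that the known lists of extremal rays can never be completed.

\begin{corollary}
\label{cor:list}
For $g$ and $n$ as above, $\BEff(\BM_{g,n})$ is not generated, as a convex cone, by a computable sequence of semialgebraic sets defined over $\bbQ$.
\end{corollary}

Our constant $N_0$ is very large. The method says nothing about $\BM_g$ itself, where to our knowledge polyhedrality remains open. It also does not decide whether bigness or effectivity can be tested by an algorithm.

The strategy is as follows. We take a rational variety with many birational involutions that are isomorphisms in codimension one, and an eigenclass $D$ of a product of them. The largest asymptotic order of vanishing of $D$ along a valuation is a convergent series, whose terms are read off from the orbit of the valuation. We choose the valuation so that this orbit runs a universal machine. Every test of a counter then leaves a trace in the series, so its sum is unknown even when the machine never halts. The main point is to run the machine twice. One run tests counters stored as residues, and the other tests counters stored as orders of vanishing. The two traces have opposite signs, and in the sum only the halting signal survives. Finally, we convert the valuations involved into boundary divisors of $\BM_{g,n}$.

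Undecidable problems in algebraic geometry are surveyed by Poonen \cite{Po}. Yasuda \cite{Ya} studies the algorithmic approximation of nef and pseudo-effective cones, and notes the lack of an algorithm computing them. Our involutions are those of Wehler hypersurfaces, studied by Cantat and Oguiso \cite{CO}. Eigenclasses and Wehler hypersurfaces were used to produce pathological divisors in \cite{Le,FLT}, and our telescoping series is modeled on the canonical heights of \cite{Si}. The passage to boundary divisors extends the reductions to blown-up toric varieties in \cite{CT,CLTU}, in the spirit of \cite{Va}. The devices that make a computation reversible come from \cite{Be,LMT}.

The paper is arranged in the order of the proof. Section~\ref{sec:prelim} introduces the cones defined by finitely many valuations. Section~\ref{sec:wehler} studies a family of Wehler hypersurfaces, and Section~\ref{sec:machine} uses it to construct an undecidable cone. Section~\ref{sec:reduction} simplifies the valuations. In Section~\ref{sec:moduli}, we realize them on $\BM_{g,n}$ and prove the results stated above.

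\section{Preliminaries on valuations}
\label{sec:prelim}

Let $x=(x_1,\ldots,x_k)$. An \emph{arc} is a $k$-tuple $\xi$ of algebraically independent elements of $\bbQ(u,\ep)$, where $u$ is a finite set of indeterminates called \emph{parameters}. Write $\ord$ for the order at $\ep=0$. An arc defines the valuation $v_\xi(f)=\ord f(\xi)$ on $\bbC(x)$. For $\kappa\in\bbZ^k$, the \emph{monomial arc} $(\ep^{\kappa_1}u_1,\ldots,\ep^{\kappa_k}u_k)$ defines the monomial valuation $v_\kappa$. For instance, $v_{(-1,\ldots,-1)}=-\deg$.

We often use the following observation. Suppose $U_1,\ldots,U_k$ have order zero and algebraically independent residues at $\ep=0$. Then the order of a polynomial in the $U_i$ with coefficients in $\bbC(\ep)$ is the least order of a coefficient.

\begin{lemma}
\label{lem:arc}
Let $\xi$ be an arc.
\begin{enumerate}
\item For every $\bbC$-derivation $\partial$ of $\bbC(x)$, there is a constant $C\geq 0$ such that $v_\xi(\partial f)\geq v_\xi(f)-C$ for all $f$.
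\item For $M\gg0$, every tuple $\xi'=\xi+O(\ep^M)$, possibly with further parameters, is an arc and $v_{\xi'}=v_\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivation extends to $\bbC(u,\ep)$. There it is a combination of $\partial/\partial\ep$ and the $\partial/\partial u_j$, each of which lowers the order by at most one. This proves (1). For (2), take $M$ larger than the constants of the $\partial/\partial x_i$. For a non-zero polynomial $f$, every term of the Taylor expansion of $f(\xi')$ at $\xi$, other than $f(\xi)$, then has order greater than $v_\xi(f)$.
\end{proof}

A \emph{list} is a tuple $V=(v_1,\ldots,v_r)$ of valuations defined by arcs, with $v_1=-\deg$. Let $K(V)$ be the set of $d\in\bbR^r$ such that for every $\eta>0$, there are a non-zero $f\in\bbC[x]$ and an integer $m>0$ with
$$v_i(f)\geq -m(d_i+\eta)\quad\text{for all } i.$$
This is a closed convex cone. Replacing $f$ by a power makes $m$ arbitrarily large, so rounding errors can always be absorbed into $\eta$. The constants implicit in $O(m\eta)$ below do not depend on $f$, $m$ or $\eta$.

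We call a subset of $\bbR^s$ \emph{representable} if it is the preimage of some $K(V)$ under an affine map with rational coefficients. The second part of the next lemma is a form of Cutkosky's use of split projective bundles \cite{Cu}.

\begin{lemma}
\label{lem:closure}
Finite intersections of representable sets are representable. If $Q\subset\bbR^s\times\bbR$ is representable, then so is
$$\{(p,a,b) : (p,y)\in Q \text{ for some } y \text{ with } a\leq y\leq b\}.$$
\end{lemma}

\begin{proof}
For the first claim, it suffices to represent $K(V)\times K(V')$, where $V$ and $V'$ are lists in disjoint sets of variables $x$ and $x'$. Extend each arc by setting the other variables equal to new parameters, and bound the total degree by $d_1+d_1'$. If $f(x)$ and $f'(x')$ satisfy their respective inequalities, then $ff'$ satisfies all of them. Conversely, suppose $F(x,x')$ satisfies all of them. Then its coefficients with respect to $x'$ satisfy those of $V$, and its coefficients with respect to $x$ satisfy those of $V'$.

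For the second claim, write $Q=\{(p,y):\Phi(p)+yc\in K(V)\}$. After rescaling $y$, we may assume $c\in\bbZ^r$. Add a variable $z$, and extend the $i$th arc by $z=\ep^{c_i}u'$, with $u'$ a new parameter. The resulting valuation is
$$\tilde v_i\Big(\sum_j f_jz^j\Big)=\min_j\,(v_i(f_j)+jc_i).$$
Impose the conditions
$$\tilde v_i(F)\geq -m(\Phi_i(p)+ac_i+\eta),\qquad \deg_zF\leq m(b-a+\eta).$$
They bound $\deg F/m$ by an affine function of $(p,a,b)$ up to $O(\eta)$, and we append this bound. They hold for $F$ if and only if they hold for each term $f_jz^j$. For such a term, they say that $y=a+j/m$ lies in $[a,b+\eta]$ and that $f_j$ satisfies the inequalities for $\Phi(p)+yc$. The claim follows since $K(V)$ is closed.
\end{proof}

\section{Geometry of a family of Wehler hypersurfaces}
\label{sec:wehler}

Take variables $x_1,\ldots,x_N$ with $N\geq 4$, some of which are grouped into disjoint \emph{blocks} of four. Let $\Lambda$ be the set of monomials that have degree at most two in each variable and total degree at least four in the variables of each block. Define
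$$X=\Big\{F=\sum_{\mu\in\Lambda}c_\mu\,\mu=0\Big\}\subset\bbP^{|\Lambda|-1}\times(\bbP^1)^N,$$
where $F$ is regarded as a form of multidegree $(1,2,\ldots,2)$. The condition on the blocks makes every member of the family singular. It will allow us to store unbounded integers as orders of vanishing.

\subsection{The involutions}

Fix two distinct monomials $\mu_0,\mu_1\in\Lambda$, and consider the Cartier divisors
$$Z_0=\{c_{\mu_1}=0\},\qquad Z_i=\{x_i=\infty\},\qquad Z_i'=\{x_i=0\}\qquad(1\leq i\leq N)$$
on $X$. Write $F=A_ix_i^2+B_ix_i+C_i$. Let $s_i$ be the birational involution of $X$ that exchanges the two roots, so that
$$s_i:\ x_i\mapsto -x_i-\frac{B_i}{A_i}=\frac{C_i}{A_ix_i}.$$

\begin{lemma}
\label{lem:wehler}
The variety $X$ is normal and irreducible. Each $s_i$ is an isomorphism in codimension one, with $s_i^*Z_j=Z_j$ for $j\neq i$ and $s_i^*Z_i=\{A_i=0\}-Z_i$.
\end{lemma}

\begin{proof}
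To a point of a product of projective lines, attach the monomial with exponent zero in the coordinates that vanish there and exponent two in the others. As a form, this monomial does not vanish at the point. If at most two coordinates of a point of $(\bbP^1)^N$ vanish, the monomial lies in $\Lambda$. Hence $X$ is a projective bundle over the complement of a set of codimension three in $(\bbP^1)^N$, and the preimage of that set has codimension at least two in $X$. Since $X$ is a hypersurface, it is normal and irreducible.

Now take a point of the product with the $i$th factor omitted, and let $\mu$ be its monomial. If at most one coordinate vanishes, then $\mu$, $\mu x_i$ and $\mu x_i^2$ lie in $\Lambda$, so $A_i,B_i,C_i$ are independent linear forms in the coefficients. If two coordinates vanish, then $\mu x_i^2\in\Lambda$, so $A_i$ is a non-zero form. Thus $\{A_i=B_i=C_i=0\}$ has codimension at least three, and its preimage in $X$ has codimension at least two. Elsewhere, the projection forgetting $x_i$ is a finite double cover with involution $s_i$. The divisors $Z_j$ with $j\neq i$ are pulled back under this cover, and $Z_i$ maps isomorphically onto $\{A_i=0\}$. The formulae follow.
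\end{proof}

The classes of $Z_0,\ldots,Z_N$ are numerically independent, and we identify $\sum d_jZ_j$ with $d\in\bbR^{N+1}$. By Lemma~\ref{lem:wehler}, $s_i$ acts on $\bbR^{N+1}$ as the reflection
\begin{equation}
\label{eq:reflection}
d_i\mapsto -d_i,\qquad d_0\mapsto d_0+d_i,\qquad d_j\mapsto d_j+2d_i\quad(j\neq 0,i).
\end{equation}

\subsection{Thresholds}

Set $c_{\mu_1}=1$ and solve $F=0$ for $c_{\mu_0}$. This identifies the complement of the $Z_j$ and $Z_i'$ with $(\bbC^*)^N\times\bbA^{|\Lambda|-2}$. We call the $x_i$ and the $c_\mu$ with $\mu\neq\mu_0,\mu_1$ the \emph{affine coordinates}. An arc $\xi$ in these coordinates is a $\bbQ(u,\ep)$-point of $X$, and $s_i\xi$ is again an arc.

Let $T_\xi\subset\bbR^{N+1}\times\bbR$ be the closure of the set of pairs $(d/m,t)$, with $d$ integral and $m>0$, for which there is an effective divisor
\begin{equation}
\label{eq:E}
E=\dv f+\sum_j d_jZ_j\quad\text{with}\quad v_\xi(E)\geq mt.
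\end{equation}
Let $P$ be the closed cone spanned by the classes $d$ of effective divisors of this form. It contains no line, it is invariant under the $s_i$, and it is the slice $t=0$ of $T_\xi$. For $D\in P$, put
$$\tau_\xi(D)=\sup\{t:(D,t)\in T_\xi\}\geq0.$$

If $E$ is effective, then $f$ is a polynomial in the affine coordinates and the $x_i^{-1}$. Moreover, $v(f)\geq-\sum d_jv(Z_j)$ for every divisorial valuation $v$. Applying this to $\ord_{x_i}$ and to $-\deg$ on the affine space, we obtain integral linear forms $\ell_0,\ldots,\ell_N$, independent of $E$, such that
\begin{equation}
\label{eq:poly}
h=f\prod_{i=1}^N x_i^{\ell_i(d)}\ \text{ is a polynomial of degree at most }\ell_0(d).
\end{equation}

\begin{lemma}
\label{lem:T}
The cones $T_\xi$ and $P$ are representable.
\end{lemma}

\begin{proof}
The projective bundle structure shows that the $Z_j$ and $Z_i'$ are prime divisors. Their valuations are defined by arcs. Indeed, take $c_{\mu_1}$, $1/x_i$ or $x_i$ equal to $\ep$, set another coefficient equal to one, solve $F=0$ for a further coefficient whose monomial does not vanish on the divisor, and use the remaining coordinates as parameters.

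In terms of the polynomial $h$, conditions \eqref{eq:E} and \eqref{eq:poly} are lower bounds for the list $(-\deg,\ord_{Z_j},\ord_{Z_i'},v_\xi)$, and the bounds are linear in $(d,mt)$. They define a representable cone containing $T_\xi$. Conversely, suppose that $h$ satisfies these bounds up to an error $O(m\eta)$. Then the corresponding divisor $E$ becomes effective after adding $O(m\eta)$ times $\sum Z_j+\sum Z_i'$. This changes its class and $v_\xi(E)$ by $O(m\eta)$. Since $T_\xi$ is closed, the two cones agree.
\end{proof}

\begin{lemma}
\label{lem:step}
Suppose that all the $x_j$ and all the $c_\mu$ have non-negative order at both $\xi$ and $s_i\xi$. Then for $D=(d_0,\ldots,d_N)\in P$,
$$\tau_\xi(D)=\tau_{s_i\xi}(s_iD)-d_i\ord A_i(\xi).$$
\end{lemma}

\begin{proof}
By assumption, both valuations vanish on every $Z_j$. For $E$ as in \eqref{eq:E}, Lemma~\ref{lem:wehler} gives
$$s_i^*E=\dv(f\circ s_i)+\sum_{j\neq i}d_jZ_j+d_i\big(\{A_i=0\}-Z_i\big),$$
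and this divisor is effective if and only if $E$ is. Therefore $v_{s_i\xi}(s_i^*E)=v_\xi(E)+d_i\ord A_i(\xi)$. This linear relation passes to the closures.
\end{proof}

\subsection{Eigenclasses}

\begin{lemma}
\label{lem:eigen}
Let $i_1,i_2,\ldots$ be a sequence in $\{1,\ldots,N\}$ of period $p$ that takes at least three values and has $i_t\neq i_{t+1}$ for all $t$. Suppose that $\varphi=s_{i_p}\cdots s_{i_1}$ acts on $\bbR^{N+1}$ as a product of two reflections. Then there are a quadratic irrational $\beta>1$ and a class $D\in P$, with coordinates in $\bbQ(\beta)$, such that:
\begin{enumerate}
\item $\varphi D=\beta^{-1}D$;
\item for every $t$, the $i_t$th coordinate of $s_{i_{t-1}}\cdots s_{i_1}D$ is negative;
\item the ray $\{(a,\beta a):a\geq0\}\subset\bbR^2$ is representable.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from $H=(1,\ldots,1)\in P$ and apply reflections $s_{j_1},s_{j_2},\ldots$ in turn, with $j_l\neq j_{l+1}$. Let $b_l$ be the $j_l$th coordinate just before step $l$. By \eqref{eq:reflection} and induction, $b_l>0$, and just after step $l$ each coordinate of index $j\neq0,j_l$ exceeds $b_l$. It even exceeds $2b_l$ unless $j=j_{l-1}$. Hence $b_{l+1}>b_l$, and $b_{l+1}>2b_l$ when $j_{l+1}\neq j_{l-1}$. Since our sequence takes at least three values, $\varphi^{-n}H=s_{i_1}\cdots s_{i_{np}}H$ grows exponentially.

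The map $\varphi$ has determinant one and fixes a subspace of codimension two. Its characteristic polynomial is therefore $(T-1)^{N-1}(T^2-cT+1)$ with $c\in\bbZ$. By the exponential growth, the quadratic factor has irrational real roots $\beta^{\pm1}$ with $|\beta|>1$. Write $H=H_0+D+\overline D$, where $\varphi$ has eigenvalues $1$, $\beta^{-1}$ and $\beta$ on the three summands. Then $D\neq0$, and $\overline D$ is its Galois conjugate. We have $\beta^{-n}\varphi^{-n}H\to D$ and $\beta^{-n}\varphi^nH\to\overline D$. As $P$ contains no line, $\beta>1$ and $D,\overline D\in P$. This proves (1).

Let $-w_t$ be the coordinate in (2). Passing to the limit in the first paragraph gives $w_1\geq w_2\geq\cdots\geq0$, and (1) gives $w_{t+p}=w_t/\beta$. If one $w_t$ vanished, then all would, and $\varphi$ would fix $D$. This proves (2).

Applying $\beta^{-n}\varphi^{\pm n}$ shows that $yD+y'\overline D$ lies in $P$ if and only if $y,y'\geq0$. The two classes
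$$(b-\beta a)D+(b-\beta^{-1}a)\overline D,\qquad(\beta-\beta^{-1})\big((\beta a-b)D+(b-\beta^{-1}a)\overline D\big)$$
are linear functions of $(a,b)$ with rational coefficients. Both lie in $P$ exactly when $b=\beta a$ and $a\geq0$. Now (3) follows from Lemmas~\ref{lem:closure} and~\ref{lem:T}.
\end{proof}

\section{An undecidable representable set}
\label{sec:machine}

The goal of this section is the following result.

\begin{theorem}
\label{thm:undecidable}
There are a representable set $Q$ and a computable sequence of rational points $p_e$ such that $p_e\in Q$ if and only if the $e$th Turing machine never halts.
\end{theorem}

\subsection{A reversible program}

A counter machine has finitely many states and counters $a_1,\ldots,a_k\in\bbZ_{\geq0}$. Each state other than the halting state carries one instruction. It is either ``add one to $a_j$ and go to $q$'' or ``if $a_j=0$ go to $q$, and otherwise subtract one from $a_j$ and go to $q'$''. By \cite{Mi}, there is a counter machine that halts from state $0$ with counters $(e,0,\ldots,0)$ if and only if the $e$th Turing machine halts. We add one more counter, and after each branch of each instruction we insert a new state that increments it.

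Join each configuration $(q,a)$ to its successor. Because of the extra counter, there are no cycles, and only finitely many configurations lead to a given one. The resulting graph is therefore a forest. If the machine halts from a configuration, the component of that configuration is finite and contains a halting configuration. Otherwise, the component contains no halting configuration.

The edges fall into finitely many matchings, each of one of the forms
$$(p,a)\leftrightarrow(q,a)\ \text{ for all $a$ with } a_j=0,\qquad\quad(p,a)\leftrightarrow(q,a+\mathbf e_j)\ \text{ for all } a,$$
with $p\neq q$. Let $\sigma$ be the product of the corresponding involutions, in any order. The product of the transpositions along all the edges of a finite tree is a single cycle. Hence, as in \cite{LMT}, \emph{the forward $\sigma$-orbit of a configuration meets the halting state if and only if the machine halts from that configuration.}

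We compute $\sigma$ by a \emph{program}, that is, a finite sequence of operations on finitely many registers holding rational numbers. One register holds the state, coded as an integer. Registers $y_1,\ldots,y_k$ hold the counters. The others are scratch registers, which hold zero at the beginning and at the end. The allowed operations are the following, where $r$ is a register other than the $y_j$.
\begin{enumerate}
\item[(A)] Add to $r$ a rational polynomial $R$ of degree at most two in the other registers.
\item[(B)] Add $\pm\zeta_j$ to $r$, where $\zeta_j=1$ if $y_j=0$ and $\zeta_j=0$ otherwise.
\item[(C)] Add $\pm b$ to $y_j$, where $b$ is a scratch register holding $0$ or $1$. The result must be non-negative.
\item[(D)] \emph{Probe} a scratch register $b$ holding $0$ or $1$. This changes nothing.
\end{enumerate}

\begin{lemma}
\label{lem:program}
There is a program $\mathsf I$ that adds one to $y_1$. There is a program $\mathsf P$ that probes the indicator of the halting state and then applies $\sigma$.
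\end{lemma}

\begin{proof}
Using (A), we can add to $r$ any rational polynomial in the other registers: compute its monomials in scratch registers, add them to $r$, and undo the computation. By interpolation, we can add any function of registers that range over known finite sets. In particular, we can write the indicator of a state into a scratch register, use it in (C) or (D), and erase it. This gives $\mathsf I$ and the probe.

Let $\pi_0,\pi_1$ be involutions of the set of states, and let $r$ be the state register. To replace $r$ by $\pi_{\zeta_j}(r)$, write $\zeta_j$ into a scratch register $b$. With another scratch register $r'$, perform in turn
$$r'\leftarrow r'+\pi_b(r),\qquad r\leftarrow r-\pi_b(r'),\qquad r\leftarrow r+r',\qquad r'\leftarrow r'-r,$$
and then erase $b$ by (B). This realizes the matchings of the first form, as well as unconditional exchanges of states.

For a matching of the second form, let $q^*$ be an unused state. Exchange $q$ and $q^*$ if $y_j=0$. Subtract one from $y_j$ if the state is $q$. Exchange $p$ and $q$. Add one to $y_j$ if the state is $q$. Finally, exchange $q$ and $q^*$ if $y_j=0$. No counter becomes negative along the way.
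\end{proof}

\subsection{Two runs of the program}

Introduce one variable for each register, and a block $x_{j1},\ldots,x_{j4}$ for each counter. We call these the \emph{data variables}. A \emph{gate} consists of a data variable, called its target, and a Laurent polynomial $G$ in the data variables and $\ep$. We translate each operation of $\mathsf I$ and $\mathsf P$ into a sequence of gates. We do so in two ways, called runs $\I$ and $\II$, which have the same targets.

For (A), use the gate $r^2$ and then the gate $r^2-Rr$, both with target $r$.

For (B), use $r^2$ and then, again with target $r$,
$$(\ep^2+y_j^2)\,r^2\mp\ep^2r\ \text{ in run }\I,\qquad(\ep^2+x_{j1})\,r^2\mp x_{j1}r\ \text{ in run }\II.$$

For (C), first add $\pm b$ to $y_j$ by the two gates of (A). Put $\Delta=1\mp b$ in run $\I$ and $\Delta=\pm b$ in run $\II$. For $c\in\bbZ$, attach to the expressions $c+b$ and $c-b$ the polynomials
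$$\rho_{c+b}=\ep^{4c}(1-b)^2,\qquad\rho_{c-b}=\ep^{4c-4}b^2.$$
Then use the following four gates, with targets $x_{j1},\ldots,x_{j4}$ in this order:
$$\frac{x_{j1}}{x_{j2}}+\rho_{\Delta}\frac{x_{j2}}{x_{j1}},\qquad\quad\frac{x_{jl}}{x_{j1}}+\rho_{-\Delta}\frac{x_{j1}}{x_{jl}}\quad(l=2,3,4).$$

For (D), use the gate $br_*^2$. Its target $r_*$ is an extra register that always holds zero.

Number all the gates occurring in $\mathsf I$ and $\mathsf P$ as $G_1,G_2,\ldots$, counting repetitions separately. Also put
$$G_0=\sum_{\text{registers } r}r^2+\sum_j\sum_{l\neq l'}\frac{x_{jl}}{x_{jl'}}.$$
For each $\gamma\geq0$, introduce a new variable $z_\gamma$, called a \emph{switch}. Let $X$ be the variety of Section~\ref{sec:wehler} formed from the data variables and the switches. Let $\Pi$ be the product of all the block variables, and take $\mu_0=\Pi$ and $\mu_1=\Pi z_0^2$.

Fix a large integer $L$. In each run, define coefficients $c_\mu$ by $F=\Pi\Psi$, where
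$$\Psi=c_{\mu_0}+\sum_{\gamma\geq0}z_\gamma(z_\gamma-1)+\ep^{3L}z_0G_0+\ep^{4L}\sum_{\gamma\geq1}z_\gamma G_\gamma+\ep^{6L}\sum_{\mu\neq\mu_0,\mu_1}u_\mu\frac{\mu}{\Pi}.$$
Here the $u_\mu$ are parameters. Every monomial of $\Pi\Psi$ lies in $\Lambda$, because in each monomial of $\Psi$ the exponents of a block lie in $\{-1,0,1\}$ and have non-negative sum. We call an arc with these coefficients \emph{standard} if the following conditions hold.
\begin{itemize}
\item Each register has the form $\bar r+\ep^2U$, where $\bar r\in\bbQ$ is called its value.
\item Each switch has the form $\ep^{2L}U$ (\emph{off}) or $1+\ep^{2L}U$ (\emph{on}).
\item Each block variable has the form $\ep^\nu U$ with $\nu\geq0$, and the exponents $\nu$ within a block differ by at most $8$.
\item The elements $U$, one for each variable, have order zero. Their residues and the $u_\mu$ are algebraically independent.
\end{itemize}
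The initial arcs $\xi^\I$ and $\xi^\II$ have all values zero, all switches off and all $\nu=0$, and their elements $U$ are new parameters. The equation $F=0$ then determines $c_{\mu_0}$. All the $c_\mu$ have non-negative order.

A word in the variables acts on arcs and on classes by applying the corresponding involutions from left to right. To a gate $G_\gamma$ with target $x$, attach the word $z_\gamma\,x\,z_\gamma$. Concatenation turns $\mathsf I$ and $\mathsf P$ into words. Let $\mathsf P^{\mathrm{rev}}$ be $\mathsf P$ read backwards, and put
$$\mathsf W=\mathsf P\,z_0\,\mathsf P^{\mathrm{rev}}\,z_0.$$
The word $\mathsf W$ is a product of two conjugates of $z_0$. Hence its periodic repetition satisfies the hypotheses of Lemma~\ref{lem:eigen}.

Fix $e\geq0$, and let $i_1,i_2,\ldots$ be the letters of the infinite word $\mathsf I^e\,\mathsf W\,\mathsf W\cdots$. In each run, let $\xi_0$ be the initial arc and put
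$$\xi_t=s_{i_t}\xi_{t-1},\qquad\alpha_t=\ord A_{i_t}(\xi_{t-1}).$$
If the $t$th letter is the target $r_*$ in a copy of $\mathsf P$ (not of $\mathsf P^{\mathrm{rev}}$), let $b_t$ be the value being probed. Otherwise, let $b_t=0$.

\begin{proposition}
\label{prop:runs}
If $L$ is large enough, the following statements hold for every $e$.
\begin{enumerate}
\item In both runs, every $\xi_t$ is standard, and its exponents $\nu$ are at most $8t$. On the values of the registers, the word $\mathsf I$ performs the program $\mathsf I$, and the word $\mathsf W$ performs the program $\mathsf P$.
\item We have $\alpha_t^\I+\alpha_t^\II=E_t-4b_t$, where the integer $E_t$ can be computed from the word alone. At a fixed position in the $n$th copy of $\mathsf W$, it is a fixed affine function of $e$ and $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Below, $C$ denotes constants independent of $L$, $e$ and $t$. At a standard arc, the part of a monomial $\mu/\Pi$ that comes from one block has order at least $-16$. Indeed, it has at most two variables in the denominator and at least as many in the numerator. Registers and switches have non-negative order, and the coefficients of the gates have order at least $-8$.

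First consider the involution of a switch $z$. The coefficient of $z^2$ in $\Psi$ is $1+O(\ep^{6L-C})$, and that of $z$ is $-1+O(\ep^{3L-C})$. Therefore
$$z\mapsto1-z+O(\ep^{3L-C}),\qquad\alpha_t=\ord\Pi.$$
So the switch changes position and the arc stays standard.

Next consider the involution of a data variable. At that moment, either $z_0$ is on, or exactly one switch $z_\gamma$ with $\gamma\geq1$ is on. Put $(G,\kappa)=(G_0,3L)$ in the first case and $(G,\kappa)=(G_\gamma,4L)$ in the second. Substitute for the switches in $\ep^{-\kappa}\Psi$. The terms involving our variable are then those of $G$, together with terms whose coefficients have order at least $L-8$. If the variable is a register $r$, write $G=\mathsf a r^2+\mathsf b r+\cdots$. In every case $0\leq\ord\mathsf a\leq2$ and $\ord\mathsf b\geq0$, so
\begin{equation}
\label{eq:register}
r\mapsto-r-\mathsf b/\mathsf a+O(\ep^{L-C}),\qquad\alpha_t=\kappa+\ord(\Pi\,\mathsf a).
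\end{equation}
If it is a block variable $x$, write $G=\mathsf a x+\mathsf c/x+\cdots$. Both of these terms have order between $-C$ and $C$, so
\begin{equation}
\label{eq:block}
x\mapsto\frac{\mathsf c}{\mathsf a x}\big(1+O(\ep^{L-C})\big),\qquad\alpha_t=\kappa+\ord(\Pi\,\mathsf a/x).
\end{equation}
We check next that the new coordinate has the required form. Its element $U$ is then $\psi-U$ or $\psi/U$, where $\psi$ depends only on the other affine coordinates and on $\ep$. Hence the residues remain algebraically independent.

We go through the gates, and verify by induction that between operations the four variables of the $j$th block have order
\begin{equation}
\label{eq:levels}
4(n_j-a_j)\ \text{ in run }\I,\qquad4a_j\ \text{ in run }\II.
\end{equation}
Here $a_j$ is the value of $y_j$, and $n_j\geq a_j$ is the number of operations (C) performed so far on $y_j$.

The gates for (A) send $r$ to $-r$ and then to $r+R$. The gate for (D) preserves the value zero of $r_*$, and it has $\ord\mathsf a=2-2b_t$.

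The gates for (B) add $\pm\ep^2/(\ep^2+y_j^2)$ to $r$ in run $\I$, and $\pm x_{j1}/(\ep^2+x_{j1})$ in run $\II$. If $a_j=0$, then $\ord y_j=2$ and, in run $\II$, $\ord x_{j1}=0$. If $a_j>0$, then $\ord y_j=0$ and, in run $\II$, $\ord x_{j1}\geq4$. So both fractions equal $\zeta_j+O(\ep^2)$. For the second gate of (B), we have
\begin{equation}
\label{eq:cancel}
\ord\mathsf a=2\zeta_j\ \text{ in run }\I,\qquad\ord\mathsf a=2-2\zeta_j\ \text{ in run }\II.
\end{equation}

In (C), we have $\ord\rho_{\pm\Delta}=\pm4\Delta$, where $\Delta$ is evaluated at the value of $b$. Suppose that the block starts with order $\nu$. The first block gate sends $x_{j1}$ to $\rho_\Delta x_{j2}^2/x_{j1}$, which has order $\nu+4\Delta$. The others send $x_{jl}$ to $\rho_{-\Delta}x_{j1}^2/x_{jl}$, which has the same order. Since $|\Delta|\leq2$, the arcs remain standard, and \eqref{eq:levels} is restored.

During $\mathsf P^{\mathrm{rev}}$, the switch $z_0$ is on, so $G=G_0$. The involution of a block variable $x$ then preserves its order and has $\ord\mathsf a=-\ord x$. The involution of a register negates its value. Every register other than $r_*$ occurs an even number of times in $\mathsf P$. Hence $z_0\,\mathsf P^{\mathrm{rev}}\,z_0$ changes no value and no order. This proves (1).

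For (2), formulae \eqref{eq:register} and \eqref{eq:block} express $\alpha_t$ as an affine function of the orders of the block variables, plus the contribution of $\ord\mathsf a$ at the gates for (B) and (D). The affine function depends only on the position in $\mathsf I$ or $\mathsf W$, and it is the same in both runs. The two orders of a block variable add up to four times the number of operations (C) that have moved it. The two contributions \eqref{eq:cancel} add up to $2$. The only remaining term that depends on the computation is $-4b_t$.
\end{proof}

\subsection{The sum of the two thresholds}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
Let $\beta$ and $D$ be given by Lemma~\ref{lem:eigen} for the word $\mathsf W$. Let $D^{(e)}\in P$ be the class that the word $\mathsf I^e$ carries to $D$. Put $D(0)=D^{(e)}$ and $D(t)=s_{i_t}D(t-1)$, and let $-w_t$ be the $i_t$th coordinate of $D(t-1)$. In each run, Lemma~\ref{lem:step} gives
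$$\tau_{\xi_0}(D^{(e)})=\sum_{t\leq T}w_t\alpha_t+\tau_{\xi_T}(D(T)).$$

We claim that the last term tends to zero. At $\xi_T$, each affine coordinate is an element of $\bbQ(\ep)$ plus $\ep^\nu U$ with $0\leq\nu\leq6L+8T$, and the residues of these $U$ are algebraically independent. Expand a non-zero complex polynomial $h$ in the $U$, and look at a monomial of top degree. This shows that $v_{\xi_T}(h)\leq(6L+8T)\deg h$. By \eqref{eq:poly}, we get $0\leq\tau_{\xi_T}(D(T))=O(T\,|D(T)|)$. Since $|D(T)|$ decays exponentially, the claim follows.

Adding the two runs and using Proposition~\ref{prop:runs}, we obtain
$$\tau_{\xi^\I}(D^{(e)})+\tau_{\xi^\II}(D^{(e)})=\theta_e-4\sum_tw_tb_t,\qquad\text{where }\theta_e=\sum_tw_tE_t.$$
Each copy of $\mathsf W$ divides the weights $w_t$ by $\beta$, and $E_t$ is affine in the number of the copy. Hence $\theta_e$ lies in $\bbQ(\beta)$ and can be computed exactly from $e$. The weights of the probes are positive by Lemma~\ref{lem:eigen}(2). Therefore the sum of the two thresholds equals $\theta_e$ if the $e$th machine never halts, and is smaller otherwise.

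By Lemmas~\ref{lem:closure} and~\ref{lem:T}, the set
$$Q_1=\big\{(D',\theta):(D',y)\in T_{\xi^\I}\text{ and }(D',\theta-y)\in T_{\xi^\II}\text{ for some }0\leq y\leq\theta\big\}$$
is representable. It contains $(D^{(e)},\theta_e)$ if and only if the $e$th machine never halts.

It remains to remove the irrationality. Write $(D^{(e)},\theta_e)=a+\beta(b-b')$ with rational vectors $a,b,b'$, where $b$ and $b'$ are non-negative. Put $p_e=(a,b,b')$ and
$$Q=\{(a,b,b'):b,b'\geq0,\ a+\beta(b-b')\in Q_1\}.$$
The number $\beta b_j$ is the unique $y\in[0,\lceil\beta\rceil b_j]$ such that $(b_j,y)$ lies on the ray of Lemma~\ref{lem:eigen}(3), and likewise for $b_j'$. So $Q$ is representable by Lemma~\ref{lem:closure}.
\end{proof}

\section{Reduction to elementary valuations}
\label{sec:reduction}

Let $S$ be a set of at least two of the variables $z_1,\ldots,z_N$, and let $c\in\{0,1,\infty\}$. Let $v_{S,c}$ be the multiplicity along the subvariety of $(\bbP^1)^N$ where all the variables in $S$ equal $c$. We call these valuations \emph{elementary}. On polynomials, $v_{S,\infty}$ is minus the degree in the variables of $S$. We say that a list $V$ \emph{reduces} to $V'$ if $K(V)$ is the preimage of $K(V')$ under a rational linear map.

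\begin{proposition}
\label{prop:elementary}
Every list reduces to a list of distinct elementary valuations.
\end{proposition}

We use two moves. A \emph{flip} replaces some of the variables $x_i$ by $1-x_i$. Applying the same flip to all the arcs of a list does not change its cone. The second move is a monomial substitution.

\begin{lemma}
\label{lem:monomial}
Substitute $x_i=z_i\prod_aw_a^{\nu_{ia}}$ with $\nu_{ia}\in\bbZ$. Let $V$ be a list on $\bbC(x)$, and let $\tilde v_i$ be an extension of $v_i$ to $\bbC(z,w)$ that is defined by an arc. Let $\kappa_1,\ldots,\kappa_s$ be integral vectors spanning the space of weights on $(z,w)$ for which every $x_i$ has weight zero. Then $V$ reduces to
$$V'=(-\deg,\ \tilde v_1,\ldots,\tilde v_r,\ v_{\pm\kappa_1},\ldots,v_{\pm\kappa_s}).$$
\end{lemma}

\begin{proof}
Let $W=\prod_aw_a$. Choose an integer $J>0$ such that $f(x)W^{J\deg f}$ lies in $\bbC[z,w]$ for every $f\in\bbC[x]$. To $d\in\bbR^r$, attach the following conditions on $F\in\bbC[z,w]$, each up to an error $m\eta$:
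$$\tilde v_i(F)\geq m\big(Jd_1\tilde v_i(W)-d_i\big),\qquad v_{\pm\kappa_l}(F)\geq mJd_1v_{\pm\kappa_l}(W),\qquad\deg F\leq mJ'd_1.$$
Here $J'$ is a sufficiently large integer. The conditions define a rational linear map $\Phi$. If $d\in K(V)$, the polynomials $f(x)W^{\lceil mJ(d_1+\eta)\rceil}$ show that $\Phi(d)\in K(V')$.

Conversely, suppose that $F\neq 0$ satisfies the conditions. Write $F=\sum_jf_j(x)w^j$, where the $f_j$ are polynomials and the $j$ are integral vectors. The weights of $w^j$ under $\kappa_1,\ldots,\kappa_s$ determine $j$. So the middle conditions place every $j$ that occurs within $O(m\eta)$ of $mJd_1(1,\ldots,1)$. Consider the derivations $w_a\partial/\partial w_a$, taken with $x$ fixed. A product of $O(m\eta)$ operators of the form $w_a\partial/\partial w_a-c$ sends $F$ to a non-zero multiple of a single term $f_j(x)w^j$. By Lemma~\ref{lem:arc}(1), this lowers each $\tilde v_i$ by at most $O(m\eta)$. Hence $v_i(f_j)\geq-md_i-O(m\eta)$, and $d\in K(V)$.
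\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:elementary}]
Call a flip of a monomial arc \emph{simple}. Say that monomial arcs have height zero. Say that an arc has height at most $h+1$ if its coordinates are Laurent monomials in the coordinates of a flip of an arc of height at most $h$. Thus simple arcs have height at most one. In each step below, $M$ is a sufficiently large integer.

\emph{Step 1. Every valuation in a list is defined by an arc of height at most three.} Replacing $\ep$ by $\ep u_0$, with $u_0$ a new parameter, does not change the valuation. Each coordinate is then a ratio of two non-zero integral polynomials in the coordinates of the monomial arc $(\ep u_0,u_1,u_2,\ldots)$. For each numerator and each denominator $p=\sum n_\mu\mu$, put
$$t_\mu=\ep^Mu'\cdot\mu\cdot(1-\ep^Mu_\mu).$$
Here $u'$ is one new parameter, and there is a separate new parameter $u_\mu$ for each monomial of each polynomial. The $t_\mu$ form an arc of height at most one, and the products $\prod_\mu(1-t_\mu)^{n_\mu}$ form an arc of height at most two. Moreover,
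$$1-\prod_\mu(1-t_\mu)^{n_\mu}=\ep^Mu'\big(p+O(\ep^M)\big).$$
The ratios of these expressions form an arc of height at most three. By Lemma~\ref{lem:arc}(2), it defines the original valuation.

\emph{Step 2. Every list reduces to a list of simple arcs.} Suppose all the arcs have height at most $h+1$. Write the $l$th arc as $\mu_l(\omega_l)$, where $\mu_l$ is a tuple of Laurent monomials and $\omega_l$ is a flip of an arc of height at most $h$. Take a separate set of variables $w^{(l)}$ for each $l$, and substitute $x=z\prod_l\mu_l(w^{(l)})$ coordinatewise. To extend the $l$th valuation, put $w^{(l)}=\omega_l$, and set every other variable equal to $1-\ep^Mu$ with its own new parameter $u$. This is an extension by Lemma~\ref{lem:arc}(2).

Apply Lemma~\ref{lem:monomial}, and then flip the variables in each $w^{(l)}$ so as to undo the flip in $\omega_l$. Each new arc is either simple, or an arc of height at most $h$ padded by a simple arc. If $h\geq1$, all the heights are now at most $h$. If $h=0$, all the arcs are simple. We conclude by induction.

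\emph{Step 3. A list of simple arcs reduces to a list of monomial valuations and distinct valuations $v_{S,1}$.} Apply Lemma~\ref{lem:monomial} to the substitution $x_j=Y_j/Y_j'$, taking for $\kappa_j$ the indicator vector of the pair $\{Y_j,Y_j'\}$. Then flip all the variables, so that
$$x_j=\frac{1-y_j}{1-y_j'}.$$
Lift a coordinate $x_j=1-\ep^\nu u$ to $(y_j,y_j')=(\ep^\nu u,\ \ep^Mu')$. Lift a coordinate $x_j=\ep^\nu u$ to $(\ep^{\nu-M}uu',\ \ep^{-M}u')$. By Lemma~\ref{lem:arc}(2), this extends each valuation of the list to a monomial valuation in $(y,y')$. After the flip, $v_{\kappa_j}$ becomes $v_{\{y_j,y_j'\},1}$, while $v_{-\kappa_j}$ and $-\deg$ remain monomial.

\emph{Step 4.} Apply Lemma~\ref{lem:monomial} once more, as in \cite{CT,CLTU}. Each new variable has an exponent vector, which lists its exponents in the old variables. Choose a cube centered at the origin that contains the standard basis and the weights of all the monomial valuations in the list. Choose the substitution so that the exponent vectors are the lattice points of this cube, each repeated many times.

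A monomial valuation of weight $\kappa$ extends to $v_{S,0}$, where $S$ is a pair of variables with exponent vectors $\kappa$ and $0$. We use disjoint pairs for different members of the list. A valuation $v_{S,1}$ extends to $v_{S',1}$, where $S'$ consists of the $z_i$ corresponding to $S$ and all the $w_a$.

For $\kappa_1,\ldots,\kappa_s$, take the indicator vectors of all triples of variables whose exponent vectors add up to zero. To see that they span, consider a real function on the set of variables whose sum over each such triple is zero. It vanishes on the variables with exponent vector zero, as there are at least four of them. It therefore depends only on the exponent vector and is odd. Finally, it is additive within the cube, and hence linear in the exponent vector, as required.

The valuations $v_{\pm\kappa_l}$ are $v_{S,0}$ and $v_{S,\infty}$ with $|S|=3$. So the new list consists of distinct elementary valuations.
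\end{proof}

\section{Pseudo-effective divisors on $\BM_{g,n}$}
\label{sec:moduli}

We now realize elementary valuations as boundary divisors, simultaneously in all genera.

\begin{proposition}
\label{prop:moduli}
Let $V=(v_1,\ldots,v_r)$ be a list of distinct elementary valuations in $N$ variables. If $g\geq0$ and $n\geq N(g+1)+3$, then $K(V)$ is the preimage of $\BEff(\BM_{g,n})$ under a rational linear map.
\end{proposition}

\begin{proof}
A class is pseudo-effective if and only if its pullback under a forgetful map is. So we may assume that $n=N(g+1)+3$. Label three of the marked points $q_0,q_1,q_\infty$, and group the others into divisors $P_1,\ldots,P_N$ of degree $g+1$. On a general pointed curve $C$, the series $|P_a|$ is a pencil. Normalize the map $C\to\bbP^1$ that it defines by $q_c\mapsto c$, and let $z_a$ be the image of $P_a$. This defines rational functions $z_1,\ldots,z_N$ on $\BM_{g,n}$.

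Let $\mathbb K$ be the function field of the moduli space of tuples $(C;q_0,q_1,q_\infty;L_1,\ldots,L_N)$, where $L_a\in\Pic^{g+1}(C)$. Over the generic point of $\MM_{g,3}$, there are proper surjective morphisms
$$\BM_{g,n}\to C^{N(g+1)}\to\big(C^{(g+1)}\big)^N\to\Pic^{g+1}(C)^N.$$
The first is birational. The second is the quotient by $\mathfrak G=(\mathfrak S_{g+1})^N$. The generic fiber of the third is $(\bbP^1)^N$ over $\mathbb K$, with coordinates $z_a$. Hence the $\mathfrak G$-invariant rational functions on $\BM_{g,n}$ form the field $\mathbb K(z)$.

Suppose $v_i=v_{S,c}$. We say that a boundary divisor has \emph{type $i$} if its general curve has a rational tail carrying exactly $q_c$ and one point of $P_a$ for each $z_a\in S$. Such a divisor $\Gamma$ arises from the blowup of $C^{N(g+1)}$ along the locus where these points equal $q_c$. The quotient map is \'etale at the generic point of this locus, and the condition $q_c\in P_a$ defines the reduced divisor $z_a=c$. Therefore $\ord_\Gamma$ restricts to $v_{S,c}$ on $\mathbb K(z)$. Since the $v_i$ are distinct, no divisor has two types.

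For $d\in\bbR^r$, let $\Phi(d)$ be the divisor whose coefficient along a prime divisor $\Gamma$ is $d_i$ if $\Gamma$ has type $i$, and is
$$d_1\cdot\max(0,-\ord_\Gamma z_1,\ldots,-\ord_\Gamma z_N)$$
otherwise. This divisor is $\mathfrak G$-invariant and depends linearly on $d$. If a polynomial $f$ satisfies $v_i(f)\geq-m(d_i+\eta)$ for all $i$, then
$$\dv f(z)+m\,\Phi(d_1+\eta,\ldots,d_r+\eta)\geq0.$$
So $\Phi(d)$ is pseudo-effective for every $d\in K(V)$.

Conversely, suppose that $\Phi(d)$ is pseudo-effective. Fix a $\mathfrak G$-invariant effective ample divisor $A$. For every $\eta>0$, the divisor $\Phi(d)+\eta A$ is big. Hence there are a non-zero rational function $h$ and an arbitrarily large integer $m$ with
$$\dv h+m(\Phi(d)+\eta A)\geq0.$$
Replacing $h$ by the product of its conjugates and $m$ by $|\mathfrak G|m$, we may assume that $h\in\mathbb K(z)$. The divisors of type $i$ give $v_i(h)\geq-md_i-O(m\eta)$.

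Every prime divisor of $\bbA^N_{\mathbb K}$ is dominated by a prime divisor $\Gamma$ of $\BM_{g,n}$. The $z_a$ are regular along $\Gamma$, and $\Gamma$ has no type because $|S|\geq2$. So $\Gamma$ does not occur in $\Phi(d)$. It follows that the poles of $h$ on $\bbA^N_{\mathbb K}$ lie on a fixed hypersurface and have order $O(m\eta)$. Clearing them, we obtain a non-zero polynomial $f\in\mathbb K[z]$ with $v_i(f)\geq-md_i-O(m\eta)$. These are linear conditions on the coefficients of $f$, defined over $\bbC$. They therefore also hold for the components of $f$ in a $\bbC$-basis of $\mathbb K$, and we conclude that $d\in K(V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Q$ and $p_e$ be as in Theorem~\ref{thm:undecidable}. By Proposition~\ref{prop:elementary}, $Q$ is the preimage of $K(V)$ under a rational affine map, for a list $V$ of distinct elementary valuations. Let $N_0$ be the number of variables of $V$. By Proposition~\ref{prop:moduli}, $Q$ is the preimage of $\BEff(\BM_{g,n})$ under a rational affine map $\Phi$, whenever $n\geq N_0(g+1)+3$. For fixed $g$ and $n$, this map is given by finitely many rational numbers. Let $D_e$ be the integral class obtained from $\Phi(p_e)$ by clearing denominators. The sequence $D_e$ is computable, and $D_e$ is pseudo-effective if and only if the $e$th machine never halts.
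\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:list}]
Suppose that such a sequence of sets exists. By the theorems of Carath\'eodory and Tarski, we can decide whether $D_e$ lies in the convex cone generated by the first $l$ of them. Searching over all $e$ and $l$, we could then enumerate the Turing machines that never halt. This is impossible.
\end{proof}

\end{document}
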